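# The homology of the derived commuting scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berest, Felder, Patotski, Ramadoss and Willwacher conjectured a formula for the $G$-invariant part of the homology of the derived commuting scheme of a reductive Lie algebra. We determine the whole homology algebra, in every characteristic not dividing the order of the Weyl group. Every homology module is Cohen–Macaulay. We deduce that the commutator ideal is of linear type with Cohen–Macaulay Rees algebra. We also deduce that the variety of pairs of commuting complex $n\times n$ matrices does not have rational singularities for $n\ge 21$.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$, with maximal torus $T$ and Weyl group $W$. Let $\mathfrak h\subset\mathfrak g$ be the Lie algebras of $T$ and $G$, of dimensions $r$ and $N$. **We assume throughout that $|W|$ is invertible in $k$.** Put
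$$S=k[\mathfrak g\times\mathfrak g],\qquad K=S\otimes\Lambda^\bullet\mathfrak g^*,\qquad (d\varphi)(x,y)=\varphi([x,y])\quad(\varphi\in\mathfrak g^*).$$
Thus $K$ is the Koszul complex of the commutator, and $H_0(K)=S/I$ is the coordinate ring of the commuting scheme $C$.

In characteristic zero, $K$ represents the derived representation scheme $\mathrm{DRep}_{\mathfrak g}(\mathfrak a)$ of the two-dimensional abelian Lie algebra $\mathfrak a$. The main conjecture of [BFPRW, §8.1] says that the derived Harish-Chandra homomorphism
$$\Phi:K^G\longrightarrow\big(k[\mathfrak h\times\mathfrak h]\otimes\Lambda^\bullet\mathfrak h^*\big)^W,$$
given by restriction, is a quasi-isomorphism.

### Previous results

* [BFPRW] proves the conjecture for $\mathfrak{gl}_2$, for $\mathfrak{sl}_2$, and for the stable limits of the classical series.
* Li, Nadler and Yun [LNY] use Langlands duality to compute the derived invariant functions on the commuting scheme of a complex reductive group, and deduce that $k[C]^G$ is reduced. We regard the computation of the invariant homology in characteristic zero as essentially theirs.
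* Ginzburg [Gi] proves over $\mathbb C$ that the normalized isospectral commuting variety is Gorenstein, and that the normalization of $C_{\rm red}$ is Cohen–Macaulay.
* Sempliner and Yang [SY] prove that $C$ and its group analogue are normal and Cohen–Macaulay. They allow characteristic $0$, or characteristic $p$ larger than the Coxeter numbers, with $p\ne19$ for $E_7$ and $p\neq31$ for $E_8$. They reach $p\nmid|W|$ conditionally on expected results in local geometric Langlands. See [Ch, SXY] for earlier announcements and [Go] for $G_2$.

These results concern either the invariant part of $H_\bullet(K)$, or $H_0(K)$ and its canonical module $H_r(K)$. We compute all of $H_\bullet(K)$.

### New results

Let $X^\flat=G/T\times\mathfrak h\times\mathfrak h$, with the $W$-action $w(gT,t_1,t_2)=(gw^{-1}T,wt_1,wt_2)$. It maps to $C$ by $(gT,t_1,t_2)\mapsto(\mathrm{Ad}_gt_1,\mathrm{Ad}_gt_2)$. Let $R\subset k[X^\flat]$ be the subring of elements integral over $S$. Then $\operatorname{Spec}R$ is the normalized isospectral commuting variety.

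Define a map of dg algebras, with zero differential on the target, by
$$\Psi:K\to\big(k[X^\flat]\otimes\Lambda^\bullet\mathfrak h^*\big)^W,\qquad
\Psi(f)(gT,t_1,t_2)=(\mathrm{Ad}_g|_{\mathfrak h})^*f(\mathrm{Ad}_gt_1,\mathrm{Ad}_gt_2).$$
It is $G$-equivariant, and its restriction to $K^G$ is $\Phi$.

**Theorem A.** *The map $\Psi$ induces an isomorphism of algebras*
$$H_\bullet(K)\;\cong\;\big(R\otimes\Lambda^\bullet\mathfrak h^*\big)^W .$$
*For $0\le i\le r$, the $S$-module $H_i(K)$ is Cohen–Macaulay of dimension $N+r$. In other words, the ideal $I$ is strongly Cohen–Macaulay.*

**Corollary B.**

1. *We have $H_\bullet(K)^G\cong(k[\mathfrak h\times\mathfrak h]\otimes\Lambda^\bullet\mathfrak h^*)^W$. In characteristic zero, $\Phi$ is a quasi-isomorphism, and the constant term identity of [BFPRW, §8.2] holds for every root system.*
2. *The scheme $C$ is integral, normal and Cohen–Macaulay.*
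3. *The natural map from $\operatorname{Sym}_S(I)$ to the Rees algebra $\bigoplus_{j\ge 0}I^j$ is an isomorphism, and this algebra is Cohen–Macaulay.*

**Theorem C.** *For $n\geq21$, the commuting variety of $\mathfrak{gl}_n(\mathbb C)$ does not have rational singularities.*

To my knowledge, Theorem A, Corollary B(3) and Theorem C are new already for $\mathfrak{gl}_n(\mathbb C)$. Corollary B(2) makes the conditional part of [SY] unconditional for Lie algebras. For example, it adds the primes $11\le p\le31$ for $E_8$, and $n<p<2n$ for $B_n$ and $C_n$. We do not treat commuting schemes of groups, or primes dividing $|W|$.

### Method

On a Borel subalgebra $\mathfrak b$, the commutator takes values in the nilradical $\mathfrak n$. Ginzburg [Gi] obtained $R$ from the corresponding Koszul complex on $\mathfrak n^*$. We use instead the Koszul complex on all of $\mathfrak b^*$, retaining the $r$ equations that vanish identically.

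The direct image $M$ of this complex is self-dual with exactly the same shifts as $K$. The dual of the restriction map $K\to M$ is therefore a transfer map $M\to K$. We show that the composite is a nonzero scalar, so that $K$ is a direct summand of $M$.

## 2. Preliminaries

Let $G_{sc}$ be the simply connected cover of the derived group of $G$. The order of its centre divides $|W|$, so the isogeny $Z(G)^\circ\times G_{sc}\to G$ is étale. A torus factor contributes the same tensor factor to both sides of Theorem A. **We may therefore assume that $G$ is semisimple and simply connected.**

Fix a Borel subgroup $B\supset T$, with Lie algebra $\mathfrak b=\mathfrak h\oplus\mathfrak n$. The characteristic is zero or very good, so the following standard facts hold; see [Ja].

* **(G1)** $\mathfrak g=[\mathfrak g,\mathfrak g]$ has trivial centre and a nondegenerate invariant symmetric form, for which $\mathfrak b^\perp=\mathfrak n$.
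* **(G2)** $\dim G_x=\dim\mathfrak g_x$ for all $x\in\mathfrak g$. Centralizers of semisimple elements are Levi subgroups. There are finitely many nilpotent orbits.
* **(G3)** $k[\mathfrak g]^G=k[P_1,\dots,P_r]\cong k[\mathfrak h]^W$. The map $G/T\times\mathfrak h^{\rm reg}\to\mathfrak g^{\rm rs}$ onto the regular semisimple locus is a $W$-torsor. A regular element, meaning one with $\dim\mathfrak g_x=r$, lies in finitely many Borel subalgebras.
* **(G4)** For $e$ nilpotent there is a cocharacter $\lambda$ with $\mathrm{Ad}_{\lambda(s)}e=s^2e$ whose weights on $\mathfrak g_e$ are nonnegative. The variety of Borel subalgebras containing $e$ has dimension $(\dim\mathfrak g_e-r)/2$.

Besides the homological degree we use a grading by *weight*. Linear functions on $\mathfrak g\times\mathfrak g$ have weight $1$, and Koszul generators have weight $2$. Thus $\omega_S=S(-2N)$.

Let $L$ be a Levi subgroup, $\mathfrak z$ the centre of $\mathfrak l$, and $\mathfrak z^\circ\subset\mathfrak z$ the set of elements with centralizer $\mathfrak l$. For nilpotent $e\in\mathfrak l$, let $C(\mathfrak l,e)$ be the set of $(x,y)\in C$ with $x\in G\cdot(\mathfrak z^\circ+e)$. Finitely many such sets cover $C$.

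**Lemma 2.1.** *We have $\dim C(\mathfrak l,e)\le N+\dim\mathfrak z$. The scheme $C$ has dimension $N+r$, and its only component of that dimension is the closure of $C^{\rm rs}=C(\mathfrak h,0)$. The set of $(x,y)\in C$ with neither $x$ nor $y$ regular has dimension at most $N+r-2$.*

*Proof.* The set $C(\mathfrak l,e)$ is the image of the irreducible variety $G\times\mathfrak z^\circ\times\mathfrak l_e$. The group $L_e$, of dimension $\dim\mathfrak l_e$, acts freely on the fibres. This gives the bound. Since $C^{\rm rs}$ is a rank $r$ vector bundle over $\mathfrak g^{\rm rs}$, the second assertion follows.

For the third, only the case $\dim\mathfrak z=r-1$ needs attention. If $e\ne0$, then $x$ is regular. If $e=0$, the irreducible set $C(\mathfrak l,0)$ contains pairs with $y$ regular, so its part with $y$ irregular has dimension at most $N+r-2$. ∎

Let $\mathfrak p\subset S$ be the prime ideal of the closure of $C^{\rm rs}$. It has height $N-r$. Put
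$$F=\operatorname{Frac}(S/\mathfrak p),\qquad E=k(X^\flat).$$
By (G3), $E/F$ is Galois with group $W$. Since $W$ acts faithfully on $\mathfrak h$, the field $E$ is generated as an $F$-algebra by $k[\mathfrak h\times\mathfrak h]$.

Write $\underline{\mathfrak b}$ and $\underline{\mathfrak n}$ for the tautological bundles on $G/B$ and for their pullbacks. The quotient $\underline{\mathfrak b}/\underline{\mathfrak n}$ is the trivial bundle with fibre $\mathfrak h$, and
$$\omega_{G/B}\cong\det\underline{\mathfrak n}\cong\det\underline{\mathfrak b}.\tag{2.1}$$
Let $Z=G\times_B\mathfrak b$, with its natural maps $\mu:Z\to\mathfrak g$ and $\nu:Z\to\mathfrak h$. It is smooth of dimension $N$, and $\omega_Z$ is trivial by (2.1).

**Proposition 2.2.** *We have $H^b(Z,\Omega^a_Z)=0$ for $a+b>N$.*

Over $\mathbb C$ this is a standard consequence of Saito's theory [Sa]. Since $\mu$ is small, the direct image of the constant Hodge module is a single Hodge module. The complex $R\mu_*\Omega^a_Z[N-a]$ is a graded piece of its de Rham complex, so it lies in cohomological degrees $\le0$. Section 5 proves the proposition in all our characteristics, independently of Sections 3 and 4.

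## 3. Two Koszul complexes for the Borel subalgebra

Let $Y=G\times_B(\mathfrak b\times\mathfrak b)$. It has a projective map $\pi:Y\to\mathfrak g\times\mathfrak g$ and a map to $\mathfrak h\times\mathfrak h$. There is also an obvious map $j:X^\flat\to Y$.

The commutator $[x,y]$ is a section of $\underline{\mathfrak n}$, hence also of $\underline{\mathfrak b}$. Let
$$\mathcal K_{\mathfrak n}=\Lambda^\bullet\underline{\mathfrak n}^*,\qquad \mathcal K_{\mathfrak b}=\Lambda^\bullet\underline{\mathfrak b}^*$$
be the two Koszul complexes on $Y$, and put
$$P=R\Gamma(Y,\mathcal K_{\mathfrak n}),\qquad M=R\Gamma(Y,\mathcal K_{\mathfrak b}).$$
These are bounded complexes of graded $S$-modules. Their homology is finitely generated and supported on $C$.

On the derived category of graded $S$-modules, define
$$\mathbb D=R\mathrm{Hom}_S(-,\omega_S)[N].$$

**Lemma 3.1.** *There are weight-preserving isomorphisms $K\cong\mathbb DK$ and $M\cong\mathbb DM$. The second commutes with multiplication by elements of $k[\mathfrak h\times\mathfrak h]$. Forgetting weights, we also have $P\cong R\mathrm{Hom}_S(P,S)[N-r]$.*

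*Proof.* The first isomorphism is self-duality of the Koszul complex, since $\Lambda^N\mathfrak g^*$ has weight $2N$.

Put $\beta=\dim\mathfrak b$, so that $\dim Y=N+\beta$. For a bounded complex $\mathcal F$ of graded vector bundles on $Y$, Grothendieck duality for $\pi$ gives
$$R\mathrm{Hom}_S\big(R\Gamma(Y,\mathcal F),\omega_S[2N]\big)\cong R\Gamma\big(Y,\mathcal F^\vee\otimes\omega_Y\big)[N+\beta].$$
Koszul self-duality gives $\mathcal K_{\mathfrak b}^\vee\cong\mathcal K_{\mathfrak b}\otimes\det\underline{\mathfrak b}\,[-\beta]$, where the determinant has weight $-2\beta$. On the other hand, $\omega_Y\cong\omega_{G/B}\otimes(\det\underline{\mathfrak b})^{-2}$ has weight $2\beta$. By (2.1), both the line bundles and the weights cancel, so $\mathbb DM\cong M$. The isomorphisms used are natural with respect to multiplication by global functions on $Y$.

The calculation for $P$ is the same, using $\operatorname{rank}\underline{\mathfrak n}=\beta-r$. ∎

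Over $\mathbb C$, the next proposition is due to Ginzburg [Gi].

**Proposition 3.2.** *The complex $P$ has homology only in degree $0$, and $j^*$ identifies the algebra $H_0(P)$ with $R$. This is a finite Cohen–Macaulay $S$-module of dimension $N+r$.*

*Moreover, the open set $X^\circ\subset X^\flat$ where $t_1$ or $t_2$ is regular maps isomorphically onto an open subset of $\operatorname{Spec}R$.*

*Proof. Step 1: $P$ has no cohomology in positive cohomological degrees.* On $Z\times\mathfrak g\times\mathfrak h$, consider the section
$$\sigma(\,\cdot\,,y,t)=d\big(\langle y,\mu\rangle-\langle t,\nu\rangle\big)$$
of the pullback of $\Omega^1_Z$. There is an exact sequence
$$0\to\underline{\mathfrak n}=(\mathfrak g/\underline{\mathfrak b})^*\to\Omega^1_Z\to\underline{\mathfrak b}^*\to0.$$
The image of $\sigma$ in $\underline{\mathfrak b}^*$ is the functional $v\mapsto\langle y,v\rangle-\langle t,v\bmod\underline{\mathfrak n}\rangle$. It depends linearly and surjectively on $(y,t)$, so it is a regular section. Its zero scheme is
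$$\{y\in\underline{\mathfrak b},\ t=y\bmod\underline{\mathfrak n}\}\cong Y.$$
On this zero scheme, $\sigma$ is the section $\xi\mapsto\langle y,[\xi,x]\rangle=\langle[x,y],\xi\rangle$ of $(\mathfrak g/\underline{\mathfrak b})^*$.

The exact sequence splits locally. Hence the natural map from the Koszul complex of $\sigma$ to $\mathcal K_{\mathfrak n}$ is a quasi-isomorphism. We obtain a spectral sequence
$$H^b(Z,\Lambda^iT_Z)\otimes k[\mathfrak g\times\mathfrak h]\ \Longrightarrow\ H^{b-i}(P).$$
Since $\Lambda^iT_Z\cong\Omega_Z^{N-i}$, Proposition 2.2 kills all terms with $b>i$.

*Step 2: concentration in degree $0$.* The homology of $P$ is supported in codimension at least $N-r$, by Lemma 2.1. Thus $\mathrm{Ext}^a_S(H_iP,S)=0$ for $a<N-r$. By Step 1, $H_iP=0$ for $i<0$. Therefore $R\mathrm{Hom}_S(P,S)[N-r]$ has no cohomology in negative cohomological degrees.

By Lemma 3.1, this complex is $P$. So $P$ is a single module $R'$, and $\mathrm{Ext}^a_S(R',S)=0$ for $a\ne N-r$. Hence $R'$ is Cohen–Macaulay of codimension $N-r$. By Lemma 2.1, its only associated prime is $\mathfrak p$.

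*Step 3: identification of $R'$.* As the degree-zero hypercohomology of a sheaf of commutative dg algebras, $R'$ is a commutative $S$-algebra.

If $x\in\mathfrak b$ is regular, then $\operatorname{ad}x:\mathfrak b\to\mathfrak n$ has kernel of dimension at most $r$, so it is surjective. Thus, over the locus where $x$ is regular, $\mathcal K_{\mathfrak n}$ resolves the structure sheaf of a smooth variety, namely a rank $r$ vector bundle over $\mu^{-1}(\mathfrak g^{\rm reg})$. This variety is finite over $\mathfrak g^{\rm reg}\times\mathfrak g$ by (G3). It is therefore the corresponding open subset of $\operatorname{Spec}R'$. Its part over $\mathfrak g^{\rm rs}\times\mathfrak g$ is identified by $j$ with $G/T\times\mathfrak h^{\rm reg}\times\mathfrak h$. The same statements hold with $x$ and $y$ interchanged.

Since $\mathfrak p$ is the only associated prime of $R'$, the map $j^*:R'\to k[X^\flat]$ is injective, and $\operatorname{Frac}R'=E$. The ring $R'$ is Cohen–Macaulay. By the preceding paragraph and Lemma 2.1, it is regular in codimension one. So it is normal. Being finite over $S$, it equals $R$. The assertion about $X^\circ$ follows from the preceding paragraph. ∎

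The weight grading on $R$ is given by polynomial degree in $(t_1,t_2)$. It is nonnegative and $W$-stable. Its weight-zero part is a finite-dimensional domain, hence equals $k$.

Restriction of linear forms from $\mathfrak g$ to $\underline{\mathfrak b}$ defines a chain map $\pi^*K\to\mathcal K_{\mathfrak b}$. It induces a weight-preserving morphism
$$u:K\to M.$$

**Lemma 3.3.** *There are isomorphisms $H_i(M)\cong R\otimes\Lambda^i\mathfrak h^*$, linear over $S\otimes k[\mathfrak h\times\mathfrak h]$, under which $H_i(u)$ is the map induced by $\Psi$.*

*Proof.* The sections $\mathfrak h^*\subset\underline{\mathfrak b}^*$ are cycles, because $[x,y]\in\underline{\mathfrak n}$. Filter $\mathcal K_{\mathfrak b}$ by the powers $\mathcal J^i$ of the ideal they generate. Then
$$\mathcal J^i/\mathcal J^{i+1}\cong\mathcal K_{\mathfrak n}\otimes\Lambda^i\mathfrak h^*[i].$$
By Proposition 3.2, $R\Gamma$ of this quotient is $R\otimes\Lambda^i\mathfrak h^*$, in homological degree $i$. So $R\Gamma(\mathcal J^{i+1})$ lies in homological degrees $>i$, and $R\Gamma(\mathcal K_{\mathfrak b}/\mathcal J^i)$ lies in homological degrees $<i$. The long exact sequences give
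$$H_i(M)\xleftarrow{\ \sim\ }H_i(R\Gamma\mathcal J^i)\xrightarrow{\ \sim\ }R\otimes\Lambda^i\mathfrak h^*.$$

On $X^\flat$ the commutator vanishes, and $\mathrm{Ad}_g:\mathfrak h\to\underline{\mathfrak b}$ splits the projection $\underline{\mathfrak b}\to\mathfrak h$. Restricting forms along this splitting gives a map $M\to k[X^\flat]\otimes\Lambda^\bullet\mathfrak h^*$ whose composite with $u$ is $\Psi$. If the target is filtered by $\Lambda^{\ge i}\mathfrak h^*$, this map is filtered and equals $j^*\otimes\mathrm{id}$ on graded pieces. So on $H_i$ it is the inclusion of $R\otimes\Lambda^i\mathfrak h^*$. ∎

**Lemma 3.4.** *The image of $H_i(u)$ lies in $(R\otimes\Lambda^i\mathfrak h^*)^W$. After localization at $\mathfrak p$, the image is all of $(E\otimes\Lambda^i\mathfrak h^*)^W$.*

*Proof.* The first assertion holds because $\Psi$ takes $W$-invariant values.

Let $\zeta_a\in S\otimes\mathfrak g^*$ be the differential of the invariant polynomial $P_a$ at $x$. Invariance gives $\zeta_a([x,y])=0$, so $\zeta_a$ is a cycle of $K$. The element $\Psi(\zeta_a)$ is the differential of $P_a|_{\mathfrak h}$ at $t_1$. Since $\mathfrak h\to\mathfrak h/W$ is generically étale, these $r$ elements form an $E$-basis of $E\otimes\mathfrak h^*$.

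Their $i$-fold exterior products form an $E$-basis of $E\otimes\Lambda^i\mathfrak h^*$ consisting of $W$-invariant vectors. They therefore span the invariants over $E^W=F$. ∎

## 4. The transfer and the proof of Theorem A

Using Lemma 3.1, define the weight-preserving morphism
$$\tau:M\cong\mathbb DM\xrightarrow{\ \mathbb Du\ }\mathbb DK\cong K.$$

**Lemma 4.1.** *Every weight-preserving endomorphism of $K$ in the derived category of graded $S$-modules is a scalar.*

*Proof.* Since $K$ is a bounded complex of free modules, the endomorphism is represented by a weight-preserving chain map $f$. All generators of $K_i$ have weight $2i$, so $f_i$ comes from a linear endomorphism of $\Lambda^i\mathfrak g^*$. In particular, $f_0$ is a scalar $c$.

For $i\ge1$, the restriction of $d$ to $\Lambda^i\mathfrak g^*$ is the composite
$$\Lambda^i\mathfrak g^*\to\mathfrak g^*\otimes\Lambda^{i-1}\mathfrak g^*\to S_2\otimes\Lambda^{i-1}\mathfrak g^*.$$
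The first map is comultiplication, which is injective. The second is injective because $\mathfrak g=[\mathfrak g,\mathfrak g]$. If $f_{i-1}=c$, then $d(f_i-c)=0$, and hence $f_i=c$. ∎

**Proposition 4.2.** *We have $\tau u=c\cdot\mathrm{id}_K$ with $c\neq0$.*

*Proof.* By Lemma 4.1, it suffices to show that $H_0(\tau u)(1)\ne0$ after localizing at $\mathfrak p$. For an $S$-module $V$, write $V^\dagger=\mathrm{Ext}^{N-r}_S(V,\omega_S)$. Fix a generator $\theta$ of $\Lambda^r\mathfrak h^*$, and use it to identify $H_r(M)$ with $R$, up to a shift of weight.

All the modules $H_i(M)$ are Cohen–Macaulay of codimension $N-r$. Hence $H_0(\mathbb DM)=H_r(M)^\dagger$. Self-duality of $M$ thus gives a homogeneous isomorphism
$$\alpha:R\xrightarrow{\sim}R^\dagger .$$
Put $\ell=\alpha(1)$.

*The map $\alpha$ is $R$-linear.* It is linear over $S\otimes k[\mathfrak h\times\mathfrak h]$ by Lemma 3.1. Given $\rho\in R$, choose $f\in S\setminus\mathfrak p$ such that $f\rho$ lies in the image of this ring. This is possible because $k[\mathfrak h\times\mathfrak h]$ generates $E$ over $F$. Then $f\alpha(\rho)=f\rho\ell$. Multiplication by $f$ is injective on $R^\dagger\cong R$, so $\alpha(\rho)=\rho\ell$.

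*The group $W$ acts on $\ell$ by the sign character.* It acts on $R$ by graded $S$-algebra automorphisms, and hence acts on $R^\dagger$. By duality for finite morphisms, $R^\dagger$ is the canonical module of $\operatorname{Spec}R$. Its restriction to the smooth open set $X^\circ$ is the sheaf of top forms, with the natural $W$-action. Since $\ell$ generates $R^\dagger$, it is a nowhere vanishing top form on $X^\circ$.

The complement of $X^\circ$ in $X^\flat$ has codimension two. Also, $X^\flat$ has only constant units, since $G$ is semisimple. So $\ell$ is a scalar multiple of
$$\mathrm{vol}_{G/T}\wedge dt_1\wedge dt_2,$$
the product of the invariant volume forms on the three factors. The group $W$ acts by the sign character on each of $dt_1$ and $dt_2$. It acts on $\mathrm{vol}_{G/T}$ through $\det(\mathfrak g/\mathfrak h)$, which is also the sign character because $\det\mathrm{Ad}=1$. This proves the claim.

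*Localization.* The ring $S_{\mathfrak p}$ is regular local of dimension $N-r$, and the homology of $K_{\mathfrak p}$ and $M_{\mathfrak p}$ has finite length. On modules of finite length, $\dagger$ is Matlis duality $\mathrm{Hom}(-,\mathcal I)$, where $\mathcal I$ is the injective hull of $F$. Moreover, $H_0(\mathbb Du)_{\mathfrak p}$ is the Matlis dual of $H_r(u)_{\mathfrak p}$.

Thus $\ell$ is a nonzero map $E=R_{\mathfrak p}\to\mathcal I$, and $H_0(\tau u)(1)$ corresponds to the composite
$$H_r(K)_{\mathfrak p}\xrightarrow{\ H_r(u)\ }E\xrightarrow{\ \ell\ }\mathcal I .$$
By Lemma 3.4, the image of the first map is the sign-isotypic part $E^{\rm sgn}$. Since $\ell$ transforms by the sign character,
$$\ell(e)=\ell\Big(\frac1{|W|}\sum_{w\in W}\operatorname{sgn}(w)\,we\Big)\qquad(e\in E).$$
So $\ell$ is nonzero on $E^{\rm sgn}$, and the composite is nonzero. ∎

**Proof of Theorem A.** By Proposition 4.2 and Lemma 3.3, $\Psi$ embeds $H_i(K)$ as an $S$-module direct summand of $R\otimes\Lambda^i\mathfrak h^*$. The image lies in the $W$-invariants, so it is also a direct summand of $(R\otimes\Lambda^i\mathfrak h^*)^W$.

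A complement vanishes at $\mathfrak p$ by Lemma 3.4. It is a submodule of a direct sum of copies of $R$, so it has no associated prime other than $\mathfrak p$. Hence it is zero. This proves the isomorphism, which is multiplicative because $\Psi$ is.

For $0\le i\le r$, the module $H_i(K)$ has generic rank $\binom ri>0$. It is a direct summand of a Cohen–Macaulay module of dimension $N+r$, so it is Cohen–Macaulay of that dimension. ∎

## 5. Proof of Proposition 2.2

The variety $Z$ is defined over $\mathbb Z$. Each weight component of $H^b(Z,\Omega^a_Z)$ is the cohomology of a vector bundle on the flag variety, also defined over $\mathbb Z$. By semicontinuity, it suffices to treat characteristic $p>0$ with $p\nmid|W|$.

Write $\mathrm{Fr}$ for Frobenius. A variety is *Frobenius split* if $\mathcal O\to\mathrm{Fr}_*\mathcal O$ splits as a map of modules.

**Lemma 5.1.** *The variety $Z$ is Frobenius split.*

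*Proof.* Kumar, Lauritzen and Thomsen proved that, in good characteristic, $Z_0=G\times_B\mathfrak n=\nu^{-1}(0)$ is Frobenius split and $H^{>0}(Z_0,\mathcal O)=0$; see [KLT] and [BK, Ch. 5].

Filter the ideal of $Z_0$ in $Z$ by its powers. The quotients are sums of copies of $\mathcal O_{Z_0}$, and the filtration is finite in each weight. So this ideal has no $H^1$, and $k[Z]\to k[Z_0]$ is surjective.

On a smooth variety, maps $\mathrm{Fr}_*\mathcal O\to\mathcal O$ correspond to sections of $\omega^{1-p}$ [BK, §1.3]. The weight-zero component of a splitting of $Z_0$ is again a splitting. Since $\omega_{Z/\mathfrak h}$ is trivial, this component lifts to a weight-zero section $\sigma$ of $\omega_{Z/\mathfrak h}^{1-p}$. Let $z_1,\dots,z_r$ be linear coordinates on $\mathfrak h$, and let $\phi:\mathrm{Fr}_*\mathcal O_Z\to\mathcal O_Z$ correspond to
$$\sigma\cdot(z_1\cdots z_r)^{p-1}(dz_1\wedge\dots\wedge dz_r)^{1-p}.$$
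The function $\phi(1)$ has weight zero, so it is constant. By the local formula for the Frobenius trace, its restriction to $Z_0$ is $1$. Thus $\phi$ is a splitting. ∎

The next lemma is due to Petrov [Pe]. We include a proof.

**Lemma 5.2.** *Let $X$ be smooth and Frobenius split, with Frobenius twist $X'$. Then the conjugate spectral sequence $H^b(X',\Omega^a_{X'})\Rightarrow H^{a+b}_{dR}(X)$ degenerates.*

*Proof.* Let $\mathcal D$ be the sheaf of crystalline differential operators. The Spencer resolution gives $\mathrm{Fr}_*\Omega_X^\bullet\cong R\mathcal Hom_{\mathcal D}(\mathcal O_X,\mathcal O_X)$ over $\mathcal O_{X'}$.

The algebra $\mathcal D$ is Azumaya on $T^*X'$, and it splits on the vector bundle $X\times_{X'}T^*X'$ over $X$ [BMR, §2.2]. The $\mathcal D$-module $\mathcal O_X$ has zero $p$-curvature and rank $p^{\dim X}$ over $\mathcal O_{X'}$. So its pullback corresponds, under Morita equivalence, to a line bundle on the zero section. The Koszul resolution of the zero section computes the derived endomorphisms of this line bundle by a complex with zero differential.

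Hence $\mathrm{Fr}^*\mathrm{Fr}_*\Omega^\bullet_X$ is the direct sum of its shifted cohomology sheaves. The same is then true of its direct image $\mathrm{Fr}_*\Omega_X^\bullet\otimes\mathrm{Fr}_*\mathcal O_X$. A Frobenius splitting makes $\mathrm{Fr}_*\Omega_X^\bullet$ a direct summand of this complex, so its spectral sequence degenerates. ∎

Let $f:X\to V$ be a proper map of smooth varieties, and let $v\in V$. Consider two conditions:

* **(V)** $R^bf_*\Omega^a_X$ vanishes at $v$ whenever $a+b>\dim X$.
* **(F)** Evaluation at $1$, as a map $f_*\mathcal Hom(\mathrm{Fr}_*\mathcal O_X,\mathcal O_X)\to f_*\mathcal O_X$, is surjective at $v$.

If $V$ is affine, then (F) holds everywhere exactly when $X$ is Frobenius split.

*Both conditions are preserved and reflected by smooth base change on $V$.* For étale maps this follows from flat base change. For $V\times\mathbb A^m\to V$ it follows from the Künneth formula. Locally, every smooth map is a composite of these.

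We now prove (V) for $\mu$ at every point, by induction on $\dim G$. Let $\mathcal B\subset\mathfrak g$ be the locus where it fails. This locus is closed and stable under $G$ and dilations.

**Step 1: $\mathcal B$ consists of nilpotent elements.** Suppose that $x$ is not nilpotent. The centralizer $L$ of its semisimple part is a proper Levi subgroup. Let $\mathfrak l^\circ\subset\mathfrak l$ be the open set of elements acting invertibly on $\mathfrak g/\mathfrak l$. It contains $x$, and $G\times\mathfrak l^\circ\to\mathfrak g$ is smooth. The pullback of $Z$ is $G\times\mu^{-1}(\mathfrak l^\circ)$, so $\mu^{-1}(\mathfrak l^\circ)$ is smooth.

A Borel subalgebra containing an element of $\mathfrak l^\circ$ contains a Cartan subalgebra of $\mathfrak l$, so it is fixed by the connected centre of $L$. The fixed locus of this torus in $G/B$ is a disjoint union of flag varieties of $L$. Therefore $\mu^{-1}(\mathfrak l^\circ)$ is a disjoint union of copies of the variety $Z$ for $L$, restricted to $\mathfrak l^\circ$. Splitting off the centre of $\mathfrak l$ and applying induction gives $x\notin\mathcal B$.

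**Step 2: passage to a slice.** Suppose that $\mathcal B\neq\emptyset$. By (G2), there is a nilpotent $e$ whose orbit is open in $\mathcal B$. Choose $\lambda$ as in (G4) and a $\lambda$-stable complement $\mathfrak v$ to $[\mathfrak g,e]=\mathfrak g_e^\perp$. The weights of $\lambda$ on $\mathfrak v$ are nonpositive. So the action $s\cdot x=s^2\mathrm{Ad}_{\lambda(s)^{-1}}x$ contracts $\Sigma=e+\mathfrak v$ to $e$.

The map $G\times\Sigma\to\mathfrak g$ is smooth at $(1,e)$, hence everywhere by contraction. Thus $X=\mu^{-1}(\Sigma)$ is smooth of dimension $\dim\Sigma=\dim\mathfrak g_e$. It carries a compatible $\mathbb G_m$-action. For the rest of this section, weights refer to this action.

The variety $G\times X$ is both the base change of $Z$ along $G\times\Sigma\to\mathfrak g$ and the base change of $X$ along $G\times\Sigma\to\Sigma$. Hence $X$ is Frobenius split by Lemma 5.1, and (V) fails for $X\to\Sigma$ exactly on $\Sigma\cap\mathcal B$. By transversality, $e$ is isolated in this intersection. By contraction, the intersection is $\{e\}$.

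Therefore, for $m>\dim X$, the space
$$\mathsf H^m=\bigoplus_{a+b=m}H^b(X,\Omega_X^a)$$
is finite-dimensional. We obtain a contradiction by showing that all these spaces vanish.

**Step 3: nonzero weights.** We adapt Raynaud's argument from [DI]. The inverse Cartier isomorphism multiplies weights by $p$. Lemma 5.2 and the Hodge spectral sequence therefore give
$$\dim\mathsf H^m_n=\dim H^m_{dR}(X)_{pn}\le\dim\mathsf H^m_{pn},$$
where subscripts denote weights. Iterating and using finite-dimensionality gives $\mathsf H^m_n=0$ for $n\neq0$.

**Step 4: weight zero.** We use a local cohomology calculation in the style of [Te]. Every point of $X$ has a limit as $s\to0$. By [BB], $X$ has a finite filtration by closed subsets whose successive differences are the attracting sets $X_Q^+$ of the components $Q$ of the fixed locus. Each $X_Q^+$ is an affine bundle over $Q$.

Write $T_X|_Q=T_Q\oplus\mathcal N_+\oplus\mathcal N_-$, with attracting and repelling parts $\mathcal N_\pm$, and put $c=\operatorname{rank}\mathcal N_-$. The local cohomology sheaves of $\Omega^a_X$ along $X_Q^+$ are concentrated in degree $c$. Filter by pole order, push forward to $Q$, and filter by order of vanishing along $Q$. The graded pieces are
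$$\Lambda^a\big(\Omega^1_Q\oplus\mathcal N_+^*\oplus\mathcal N_-^*\big)\otimes\det\mathcal N_-\otimes(\operatorname{Sym}^i\mathcal N_-^*)^*\otimes\operatorname{Sym}^{i'}\mathcal N_+^*\qquad(i,i'\ge0).$$
The bundles $\mathcal N_+^*$ and $\mathcal N_-$ have strictly positive weights. So weight zero occurs only when $i=i'=0$ and the exterior power uses all of $\mathcal N_-^*$ and none of $\mathcal N_+^*$. It follows that
$$H^b_{X_Q^+}(\Omega^a_X)_0\cong H^{b-c}(Q,\Omega_Q^{a-c}).$$
This vanishes for $a+b>2(c+\dim Q)$.

The repelling set of $Q$ has dimension $c+\dim Q$ and lies in $\mu^{-1}(e)$. By (G4), $2(c+\dim Q)\le\dim\mathfrak g_e=\dim X$. The long exact sequences of local cohomology now give $\mathsf H^m_0=0$ for $m>\dim X$.

This contradicts $e\in\mathcal B$. So $\mathcal B=\emptyset$, which proves Proposition 2.2. ∎

## 6. Consequences

**Proof of Corollary B.**

(1) We have $k[X^\flat]^G=k[\mathfrak h\times\mathfrak h]$, and this ring is integral over $S$ by (G3). Thus $R^G=k[\mathfrak h\times\mathfrak h]$. Now take $G$-invariants in Theorem A. In characteristic zero, $H_\bullet(K^G)=H_\bullet(K)^G$, so $\Phi$ is a quasi-isomorphism. The constant term identity is the resulting equality of Euler characteristics, as shown in [BFPRW, §8.2].

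(2) By Theorem A, $k[C]\cong R^W$ is Cohen–Macaulay. It is a normal domain because $R$ is.

(3) Herzog, Simis and Vasconcelos [HSV] proved the following. Let $I$ be an ideal of positive height in a Cohen–Macaulay ring, with Cohen–Macaulay Koszul homology. Suppose that $I_{\mathfrak q}$ is generated by at most $\operatorname{ht}\mathfrak q$ elements for every prime $\mathfrak q\supset I$. Then the symmetric and Rees algebras of $I$ coincide and are Cohen–Macaulay.

By Theorem A, only the condition on generators remains to be checked. Given $\mathfrak q$, some $C(\mathfrak l,e)$ contains a dense open subset of $V(\mathfrak q)$. Lemma 2.1 gives $\operatorname{ht}\mathfrak q\ge N-\dim\mathfrak z$.

On $\mathfrak z^\circ+e$, the map $(P_1,\dots,P_r)$ is the natural map $\mathfrak z^\circ\to\mathfrak h/W$. This map has injective differential. Indeed, $\mathfrak z$ is a direct factor of $\mathfrak h/W_L$, and $\mathfrak h/W_L\to\mathfrak h/W$ is étale along $\mathfrak z^\circ$.

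Hence at each point of $C(\mathfrak l,e)$, the syzygies $\zeta_1,\dots,\zeta_r$ of Lemma 3.4 span a subspace of $\mathfrak g^*$ of dimension at least $\dim\mathfrak z$. By Nakayama's lemma, $I$ is generated near that point by at most $N-\dim\mathfrak z$ elements. The same bound holds for $I_{\mathfrak q}$. ∎

**Proof of Theorem C.** The commuting variety of $\mathfrak{gl}_n$ is the product of that of $\mathfrak{sl}_n$ with $\mathbb A^2$. So we take $\mathfrak g=\mathfrak{sl}_n$, with $r=n-1$.

*An invariant top form of small weight.* List the monomials in two variables by increasing degree. Let $m_1,\dots,m_n$ be the first $n$, and let $d_n$ be the sum of their degrees. The polynomial
$$\Delta=\det\big(m_j(a_i,b_i)\big)_{i,j=1}^n$$
is nonzero and alternating, of degree $d_n$. It is invariant under simultaneous translation of the points $(a_i,b_i)$, because our set of monomials is closed under division. Its restriction to $\mathfrak h\times\mathfrak h$ is therefore nonzero.

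Since $I$ has height $N-r$, Koszul duality gives a graded $G$-equivariant isomorphism
$$\omega_C=\mathrm{Ext}^{N-r}_S(S/I,\omega_S)\cong H_r(K).$$
By Theorem A, $\Delta\theta$ defines a nonzero $G$-invariant section $\eta$ of $\omega_C$, of weight
$$w_n=d_n+2(n-1).$$

Suppose that $C$ has rational singularities. Then $\eta$ extends to a regular form on a resolution of $C$. Consequently $\phi^*\eta$ is regular for every dominant map $\phi$ from a smooth irreducible variety to $C$. Indeed, $\phi$ lifts to the resolution outside codimension two, and regular forms extend across such a locus.

*A degeneration.* Write matrices in blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Let $\mathfrak u$ be the space of lower left blocks, of dimension $q_n=\lfloor n^2/4\rfloor$. For $s\in\mathbb C$, define
$$\sigma_s\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}sa&b\\s^2c&sd\end{pmatrix}.$$
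For $s\ne0$, this is $s$ times conjugation by $\operatorname{diag}(1,s)$. So $\sigma_s$, applied to both matrices, maps $C$ to $C$ for every $s$, and $\sigma_s^*\eta=s^{w_n}\eta$ for $s\neq0$. Consider the dominant morphism
$$\phi:\mathbb A^1\times\mathfrak u\times C^{\rm rs}\to C,\qquad\phi(s,v,z)=\mathrm{Ad}_{1+v}\,\sigma_s(z).$$
For $s\ne0$ we have
$$\phi(s,v,z)=\sigma_s\big(\mathrm{Ad}_{1+s^{-1}v}\,z\big).\tag{6.1}$$

Choose $z=(x,y)\in C^{\rm rs}$ with $\eta_z\ne0$, and a basis $v_1,\dots,v_{q_n}$ of $\mathfrak u$. Put
$$\epsilon=\tfrac{d}{ds}\sigma_s(z)\big|_{s=1}=z+[\operatorname{diag}(0,1),z].$$
The tangent vectors $\epsilon,[v_1,z],\dots,[v_{q_n},z]$ are linearly independent. To see this, suppose that $\gamma\epsilon+[v,z]=0$ with $\gamma\in\mathbb C$ and $v\in\mathfrak u$. Then $\gamma x$ lies in both the kernel and the image of $\operatorname{ad}x$. Since $x$ is semisimple and nonzero, $\gamma=0$. Now $v$ is nilpotent and commutes with the regular semisimple element $x$, so $v=0$.

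Complete these vectors to a basis of $T_zC$ by vectors $\xi_1,\xi_2,\dots$. By (6.1), at the point $(s,0,z)$,
$$(\phi^*\eta)(\partial_s,v_1,\dots,v_{q_n},\xi_1,\xi_2,\dots)
=s^{\,w_n-1-q_n}\;\eta_z\big(\epsilon,[v_1,z],\dots,[v_{q_n},z],\xi_1,\xi_2,\dots\big).$$
The last factor is a nonzero constant. Regularity at $s=0$ therefore forces $w_n>q_n$.

*The count.* There are $21$ monomials of degree at most $5$. Hence
$$d_{21}=\sum_{i=0}^5i(i+1)=70,\qquad w_{21}=110=q_{21}.$$
For $n\ge21$, let $\delta\ge6$ be the degree of $m_{n+1}$. Then $n\ge\delta(\delta+1)/2$, so
$$w_{n+1}-w_n=\delta+2\le\frac{\delta(\delta+1)}4\le\frac n2\le q_{n+1}-q_n .$$
Thus $w_n\le q_n$ for every $n\ge21$, a contradiction. ∎
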